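# Subsampled random convolutions need only the Gaussian number of measurements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $m\gtrsim s\log(en/s)$ random samples of a convolution with a subgaussian vector give uniform, stable and robust recovery of $s$-sparse vectors, for all $s\lesssim n/(\log n\log\log n)$. Mendelson, Rauhut and Ward obtained this count for $s\lesssim\sqrt{n/\log n}$. We also prove the restricted isometry property with $m\gtrsim\delta^{-2}s\log(en/s)$ samples. The results hold on every finite abelian group. The sparsity range is sharp on $\mathbb Z_2^k$, and sharp up to a factor $\log\log n$ on $\mathbb Z_n$.

## 1. Introduction

Let $G$ be an abelian group of order $n\ge16$. Let $\xi=(\xi_i)_{i\in G}$ have independent real coordinates with mean zero and variance one. We assume they are $L$-subgaussian, that is, $\|\xi_i\|_{L_\tau}\le L\sqrt\tau$ for $\tau\ge1$. Let $\Omega\subset G$ be independent of $\xi$ and contain each point independently with probability $p=m/n\le1$. The measurement matrix $B$ is given by
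$$Bx=(\xi*x)|_\Omega,\qquad (\xi*x)_i=\sum_{j\in G}\xi_{i-j}x_j .$$
For $G=\mathbb Z_n$ it is a partial random circulant matrix.

A matrix $A$ has the restricted isometry property $\mathrm{RIP}(s,\delta)$ if $\big|\|Ax\|_2^2-1\big|\le\delta$ for all $s$-sparse unit vectors $x$. We write $\sigma_s(x)_1$ for the $\ell_1$-distance from $x$ to the $s$-sparse vectors.

### Previous results

Every matrix needs $m\gtrsim s\log(en/s)$ rows for stable sparse recovery [FPRU], and Gaussian matrices attain this bound. For convolutions, the best results I know are the following.

* **Krahmer, Mendelson and Rauhut [KMR]** proved $\mathrm{RIP}(s,\delta)$ for $m\gtrsim\delta^{-2}s\log^2s\log^2n$, for any fixed set of $m$ rows.
* **Mendelson, Rauhut and Ward [MRW]** proved stable and robust recovery, without the RIP, for $m\gtrsim s\log(en/s)$ when $s\lesssim\sqrt{n/\log n}$. For larger $s\lesssim n/\log^4n$ they need extra logarithms. If $s=n^a$ with $1/2<a<1$, their count is $s\log^3n\log\log n$. They left open whether these factors can be removed.
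* **Huang, Pang and Xu [HPX]** proved the RIP for bounded generators and random rows when $m\gtrsim_\delta s\log^2s\log n$ and $s\lesssim_\delta n/\log^4n$. They use the sampling theorem of Haviv and Regev [HR].

Burstein, Iosevich and Krause [BIK1] recently improved the Haviv–Regev count to $C_\delta\, s\log(2s)\log(2en/s)$ for subsampled flat orthogonal matrices. This is sharp for Walsh matrices in the range covered by [BLLMR]. Even if transferred to convolutions, that count would exceed the Gaussian one by a factor $\log s$.

### New results

**Theorem 1 (recovery).** There are $c,C>0$, depending only on $L$, with the following property. Suppose
$$s\le \frac{cn}{\log n\,\log\log n},\qquad m\ge Cs\log(en/s).$$
Then, with probability at least $1-2\exp(-c\min\{m,n/s\})$, the following holds for all $1\le q\le\infty$, all $x\in\mathbb R^G$ and all $y$ with $\|y-Bx\|_q\le\eta$. Every minimizer $x^\sharp$ of $\|v\|_1$ subject to $\|Bv-y\|_q\le\eta$ satisfies
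$$\|x-x^\sharp\|_1\le C\sigma_s(x)_1+\frac{C\sqrt s\,\eta}{m^{1/q}},\qquad 
\|x-x^\sharp\|_2\le \frac{C\sigma_s(x)_1}{\sqrt s}+\frac{C\eta}{m^{1/q}} .$$

This removes all extra factors from the main theorem of [MRW] and enlarges its sparsity range, with no loss in the probability estimate.

**Theorem 2 (restricted isometry).** For each $\alpha>0$ there is $C=C(L,\alpha)$ with the following property. If $0<\delta<1$,
$$m\ge C\delta^{-2}s\log(en/s)\quad\text{and}\quad n\ge C\delta^{-2}\log^2(e/\delta)\;s\log(en/s)\log n,$$
then $m^{-1/2}B$ has $\mathrm{RIP}(s,\delta)$ with probability at least $1-n^{-\alpha}$.

For fixed $\delta$, the second condition again reads $s\lesssim n/(\log n\log\log n)$. In this whole range we therefore get RIP matrices with the optimal number of rows and $O(n\log n)$ multiplication time. The earlier constructions with both properties that I know of [AL, AR, JPSSS] require $s\lesssim\sqrt n$.

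**Theorem 3 (limits of the range).** Let $\xi$ be standard Gaussian and let $n\to\infty$. Suppose that either

* $G=\mathbb Z_n$ and $n/s=o(\log n)$, or
* $G=\mathbb Z_2^k$ and $n/s=o(\log n\log\log n)$.

Then, for any choice of $m\le n$, the minimum of $\|Bx\|_2^2/m$ over $s$-sparse unit vectors tends to $0$ in probability.

In these regimes the RIP fails. The error bound of Theorem 1 for $q=2$ fails too, as one sees by taking $y=0$ and $\eta=\|Bx\|_2$.

The factor $\log\log n$ in the range for cyclic groups remains open. So does the optimal count for an arbitrary fixed set of rows.

### Method and credit

As in [MRW], we first study the full vector $\xi*x$ and then subsample it. The main step, Proposition 5, shows that $\xi*x$ is a vector with a subgaussian profile plus a small Euclidean error, uniformly in $x$.

To prove it, we split $\hat x$ into approximate level sets, as in [B2, HR]. We encode these sets by a variant of the entropic descent of [BIK1]. A Gaussian generator is then revealed one level set at a time, and each piece is coupled to a fresh Gaussian by Talagrand's transport inequality. The fresh pieces form a martingale, so their variances add and no logarithm is lost in the main term.

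For $m\le n^{0.95}$, Theorem 2 has a short independent proof (§6.1), which combines [KMR] with Bourgain's $\Lambda(q)$ theorem.

## 2. Notation and standard tools

Constants $c,C$ depend only on $L$ unless stated otherwise. Put
$$\kappa=n/s,\qquad d=s\log(e\kappa),$$
and note that $d\ge\log(en)$. The vectors $g,g'$ are independent standard Gaussians in $\mathbb R^G$.

We use $\hat x(\chi)=\sum_jx_j\overline{\chi(j)}$ for $\chi\in\hat G$, so that $\sum_\chi|\hat x(\chi)|^2=n\|x\|_2^2$. With $\tilde\xi_i=\xi_{-i}$ we have $\langle\xi*x,y\rangle=\langle x,\tilde\xi*y\rangle$.

For $1\le R\le\sqrt s$ let
$$K(s,R)=\{x\in\mathbb R^G:\ \|x\|_1\le\sqrt s,\ \|x\|_2\le1,\ \|\hat x\|_\infty\le R\}.$$
In $K(s):=K(s,\sqrt s)$ the last constraint is redundant, and $K(s)$ contains all $s$-sparse unit vectors. We write
$$z^{>t}=z1_{\{|z|>t\}},\qquad z^{\le t}=z-z^{>t},\qquad \|z\|_\Omega^2=\sum_{i\in\Omega}z_i^2 .$$

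**Gaussian comparison.** Let $N$ be a seminorm with $N\le\sigma\|\cdot\|_2$. The majorizing measure theorem gives, for $\tau\ge1$,
$$\|N(\xi)\|_{L_\tau}\le C\big(\mathbb EN(g)+\sigma\sqrt\tau\big);\tag{1}$$
see [KMR, Theorem 2.3]. By Markov's inequality, $N(\xi)$ obeys the same bound, with a larger $C$, with probability at least $1-e^{-\tau}$. Taking the least possible $\sigma$ also gives $\|N(\xi)\|_{L_\tau}\le C\|N(g)\|_{L_\tau}$.

**Subgaussian profiles.** Define the Orlicz norm
$$\|a\|_\psi=\inf\Big\{t>0:\ \tfrac1n\textstyle\sum_ie^{a_i^2/t^2}\le2\Big\}.$$
If $\|a\|_\psi\le1$, the inequality $u\le e^{u/2}$ gives
$$\|a^{>t}\|_2^2\le2ne^{-t^2/2}.\tag{2}$$
Splitting $a$ at the level $t=\sqrt{2\log(e\kappa)}$ and using homogeneity, we obtain
$$|\langle a,x\rangle|\le C\sqrt d\,\|a\|_\psi\qquad(a\in\mathbb R^G,\ x\in K(s)).\tag{3}$$

If a random vector $Z$ satisfies $\mathbb Ee^{uZ_i}\le e^{u^2\sigma^2/2}$ for all $u$ and $i$, then
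$$\mathbb E\|Z\|_\psi\le3\sigma.\tag{4}$$
Indeed, $Y=\frac1n\sum_ie^{Z_i^2/(4\sigma^2)}\ge1$ has mean at most $\sqrt2$. Jensen's inequality and $Y^{1/Y^2}\le2$ give $\|Z\|_\psi\le2\sigma Y$.

**Sampling.** For fixed $f$ we have $\mathbb E\exp(\sum_{i\in\Omega}f_i)\le\exp(p\sum_i(e^{f_i}-1))$. This has two standard consequences.

If $\|a\|_\psi\le1$, then with probability at least $1-2e^{-\tau}$,
$$\big|\|a\|_\Omega^2-p\|a\|_2^2\big|\le C(\sqrt{m\tau}+\tau).\tag{5}$$
If $0\le f_i\le1$ and $A>1$, then with probability at least $1-e^{-\tau}$,
$$\sum_{i\in\Omega}f_i\le\frac{Ap\sum_if_i+\tau}{\log A}.\tag{6}$$
For (5), use $e^{ua_i^2}-1-ua_i^2\le u^2e^{a_i^2}$ for $|u|\le1$. For (6), use $A^{f_i}-1\le Af_i$.

## 3. A descent lemma

The idea of paying for all accuracy levels with a single entropy potential appears in [BIK1]. The version below also keeps the approximants in $2K(s,R)$ and allows test vectors with large entries.

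**Lemma 4.** Let $1\le R,T\le\sqrt s$ and $t_j=2^{-j}T$. Let $\mathcal A=-\mathcal A$ be a family of at most $4n$ vectors in $\mathbb R^G$ with $T\|a\|_\infty\le\sqrt s$. Suppose that, for every probability vector $\pi$ on $G$ with $\|\pi\|_2^2\le8/s$, at most $k_0$ members of $\mathcal A$ satisfy $\sum_i\pi_ia_i^2>2$.

Then each $x\in K(s,R)$ can be given labels $\nu_1,\nu_2,\dots$, each ranging over a finite set. The label $\nu_j$ determines $\nu_1,\dots,\nu_{j-1}$, a vector $x^{(j)}\in2K(s,R)$ and a number $h_j\ge0$, and the following hold.

* **(a)** $|\langle a,x-x^{(j)}\rangle|\le t_j$ for all but at most $k_0$ members $a$ of $\mathcal A$.
* **(b)** The sum of $e^{-h_j}$ over all values of $\nu_j$ is at most $e^{-2j}$.
* **(c)** $\sum_jt_j^2h_j\le Cd\log(e\kappa T)$ for every $x$.

*Proof.* For a probability vector $w$ on $G\times\{\pm1\}$, put $X(w)_i=\sqrt s\,(w_{i,1}-w_{i,-1})$. Let $H(w)$ be the relative entropy of $w$ with respect to the uniform distribution. Let $W$ be the convex compact set of those $w$ with
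$$\|w\|_2\le2/\sqrt s,\qquad \|\widehat{X(w)}\|_\infty\le R.$$
Then $X(W)\subset2K(s,R)$. By Jensen's inequality, $H(w)\le\log(2n\|w\|_2^2)\le\log(8\kappa)$ on $W$. Every $x\in K(s,R)$ equals $X(w)$ for some $w\in W$, namely
$$w_{i,\pm1}=\frac{\max(\pm x_i,0)}{\sqrt s}+\frac{1-\|x\|_1/\sqrt s}{2n}.$$

For $\theta\in\mathbb R^G$ define
$$\Phi(\theta)=\max_{w\in W}\big(\langle\theta,X(w)\rangle-sH(w)\big).$$
The maximizer $w_\theta$ is unique. It is strictly positive, because $W$ contains the uniform distribution and $u\log u$ has slope $-\infty$ at $0$. First-order optimality gives
$$\langle\theta,X(w)\rangle-sH(w)\le\Phi(\theta)-s\,\mathrm{KL}(w\|w_\theta)\qquad(w\in W).$$

Let $\pi_\theta$ be the marginal of $w_\theta$ on $G$, so that $\|\pi_\theta\|_2^2\le8/s$. Suppose $\|y\|_\infty\le\sqrt s$. The Gibbs variational principle and the bound $e^u\le1+u+u^2$ for $|u|\le1$ give
$$\Phi(\theta+y)-\Phi(\theta)\le s\log\sum_{i,\sigma}w_\theta(i,\sigma)e^{\sigma y_i/\sqrt s}\le\langle y,X(w_\theta)\rangle+\sum_i\pi_\theta(i)y_i^2.\tag{7}$$

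Fix $x$, start from $\theta=0$, and run stages $j=1,2,\dots$. In stage $j$, as long as some $a\in\mathcal A$ satisfies
$$\sum_i\pi_\theta(i)a_i^2\le2\quad\text{and}\quad\langle a,x-X(w_\theta)\rangle>t_j,$$
take the first such $a$ in a fixed order and add $t_ja/4$ to $\theta$.

The potential $\Phi(\theta)-\langle\theta,x\rangle$ starts at $0$ and is always at least $-s\log(8\kappa)$. By (7), each step of stage $j$ lowers it by at least $t_j^2/8$. Hence the numbers $N_j$ of steps in the stages satisfy
$$\sum_jN_jt_j^2\le8s\log(8\kappa).\tag{8}$$

Let $\nu_j$ record how often each $a$ was used in each of the stages $1,\dots,j$. It determines $\theta$ at the end of stage $j$. Let $x^{(j)}=X(w_\theta)$ at that moment. Then (a) holds by the stopping rule.

Put $\beta=1/(2\kappa T^2)$ and
$$h_j=\sum_{i\le j}\big(N_i\log(1/\beta)+4s/T^2+2\big).$$
Summing $\beta^{N_i}$ over all possible records of one stage gives at most $(1-\beta)^{-4n}\le e^{4s/T^2}$. This proves (b). Since $\sum_{j\ge i}t_j^2=\frac43t_i^2$, inequality (8) gives
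$$\sum_jt_j^2h_j\le C\big(s\log(8\kappa)\log(2\kappa T^2)+s+T^2\big),$$
which proves (c). ∎

## 4. The full convolution

**Proposition 5.** Let $1\le R\le\sqrt s$ and $0<\rho\le1/2$. Put $D=d\log(e\kappa R)$ and assume
$$\rho^2n\ge D\log^2(e/\rho).\tag{9}$$
Let $\lambda(\rho)=C_1\sqrt{\log(e/\rho)}$ for a suitable $C_1=C_1(L)\ge1$. With probability at least $1-2\exp(-\rho^2n/R^2)$, the following hold for every $x\in K(s,R)$ and $z=\xi*x$.

* **(i)** $\big|\|z\|_2^2-n\|x\|_2^2\big|\le C\rho n$.
* **(ii)** $z=a+b$ with $\|a\|_\psi\le C$ and $\|b\|_2\le C\rho\sqrt n$.
* **(iii)** $\|\min(|z|,\lambda(\rho))\|_\psi\le C$ and $\|z^{>\lambda(\rho)}\|_2^2\le C\rho^2n$.

Note that always $D\le d\log(en)$.

*Proof.* Put $\tau_0=\rho^2n/R^2$. By (9), $\tau_0\ge1$.

### Step 1: level sets

Apply Lemma 4 with $T=R$, $\mathcal A=\{\pm\operatorname{Re}\chi,\pm\operatorname{Im}\chi:\chi\in\hat G\}$ and $k_0=0$. Write $u=\hat x$ and $u_j=\widehat{x^{(j)}}$. Then
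$$\|u-u_j\|_\infty\le2t_j,\qquad\sum_jt_j^2h_j\le CD.$$
Let $J$ be the least index with $t_J\le\rho$. For $1\le j\le J$ define
$$S_j=\{\chi:|u_j(\chi)|>3t_j\}\setminus(S_1\cup\dots\cup S_{j-1}).$$
These sets are disjoint and closed under conjugation, and $\nu_j$ determines $S_j$. We have $t_j<|u|\le10t_j$ on $S_j$, and $|u|\le5\rho$ outside $\bigcup_j S_j$. By Parseval's identity,
$$\sum_jt_j^2|S_j|\le n.\tag{10}$$

Let $r_0=\lceil\log_2(1/\rho)\rceil$. Put $U_{-1}=0$ and
$$U_r=\sum_{j\le J}u_{j+r}1_{S_j}\qquad(0\le r\le r_0).$$
The restrictions of $U_r$ and $U_{r-1}$ to $S_j$ are determined by $\nu_{j+r}$. On $S_j$,
$$|U_r|\le12t_j,\qquad|U_r-U_{r-1}|\le12t_{j+r},\qquad|u-U_{r_0}|\le2\rho t_j.\tag{11}$$

### Step 2: proof of (i)

Put
$$\zeta_\chi=\tfrac1n\operatorname{Re}\big(\hat g(\chi)\overline{\hat g'(\chi)}\big),\qquad\omega_\chi=\tfrac1n\big(|\hat g(\chi)|^2+|\hat g'(\chi)|^2\big).$$
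Then $\langle g*x,g'*x\rangle=\sum_\chi\zeta_\chi|u(\chi)|^2$, $\mathbb E\zeta_\chi=0$ and $|\zeta_\chi|\le\omega_\chi$. These variables are uniformly subexponential. They agree at $\chi$ and $\bar\chi$, and they are independent across conjugate pairs.

Let $\tau\ge1$. Apply Bernstein's inequality for each value of the labels, and take a union bound using Lemma 4(b). Each index $k=j+r$ arises from at most $k$ pairs $(j,r)$, and $\sum_k ke^{-2k}<\infty$. So with probability at least $1-Ce^{-\tau}$, for all $x,j,r$,
$$\sum_{\hat G}\omega_\chi\le C(n+\tau),\qquad\sum_{S_j}\omega_\chi\le C(|S_j|+h_j+\tau),$$
$$\Big|\sum_{S_j}\zeta_\chi\big(|U_r|^2-|U_{r-1}|^2\big)\Big|\le Ct_jt_{j+r}\Big(\sqrt{|S_j|(h_{j+r}+\tau)}+h_{j+r}+\tau\Big).\tag{12}$$

The first line, (10) and $D\le n$ give
$$Q:=\sum_{\hat G}\omega_\chi+\sup_x\sum_jt_j^2\sum_{S_j}\omega_\chi\le C(n+R^2\tau).$$
As $\tau\ge1$ is arbitrary, it follows that $\mathbb EQ\le Cn$.

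By Cauchy–Schwarz and (10), the sum of (12) over $j$ is at most
$$C\big(\sqrt{nD}+2^rD\big)+C2^{-r}\big(R\sqrt{n\tau}+R^2\tau\big).$$
By (9), the first bracket sums over $0\le r\le r_0$ to at most $C\rho n$. By (11), the remainder satisfies $\sum_\chi\omega_\chi\big||u|^2-|U_{r_0}|^2\big|\le C\rho Q$. Therefore
$$\sup_x|\langle g*x,g'*x\rangle|\le C\big(\rho n+R\sqrt{n\tau}+R^2\tau\big)$$
with probability at least $1-Ce^{-\tau}$. Integrating the tail, this supremum has $L_{\tau_0}$-norm at most $C\rho n$.

Let $\xi'$ be an independent copy of $\xi$. Gaussian comparison, applied in each variable in turn, gives the same bound for $\sup_x|\langle\xi*x,\xi'*x\rangle|$.

The quadratic form $\|\xi*x\|_2^2-\|\xi\|_2^2\|x\|_2^2$ in $\xi$ has zero diagonal. By decoupling [KMR, Theorem 2.4], the $L_{\tau_0}$-norm of the supremum of its absolute value is at most
$$4\,\Big\|\sup_x\big|\langle\xi*x,\xi'*x\rangle-\langle\xi,\xi'\rangle\|x\|_2^2\big|\Big\|_{L_{\tau_0}}.$$
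By Bernstein's inequality, $\langle\xi,\xi'\rangle$ and $\|\xi\|_2^2-n$ have $L_{\tau_0}$-norm at most $C(\sqrt{n\tau_0}+\tau_0)\le C\rho n$. Markov's inequality now gives (i) with probability at least $1-e^{-\tau_0}$.

### Step 3: proof of (ii)

Define
$$\|z\|_*=\inf_{z=a+b}\big(\rho\sqrt n\,\|a\|_\psi+\|b\|_2\big),\qquad N(y)=\sup_{x\in K(s,R)}\|y*x\|_* .$$
Then $N\le R\|\cdot\|_2$. By (1) with $\tau=\tau_0$, it suffices to prove
$$\mathbb EN(g)\le C\rho\sqrt n.\tag{13}$$
By monotone convergence we may restrict the supremum to a finite set. Let $x=x(g)$ be the first maximizer in that set. All objects of Step 1 are now functions of $g$ taking finitely many values.

Write $M_v$ for the Fourier multiplier with symbol $v$. All symbols below satisfy $v(\bar\chi)=\overline{v(\chi)}$, so these operators act on $\mathbb R^G$. We have
$$g*x=\sum_{r=0}^{r_0}M_{U_r-U_{r-1}}g+M_{u-U_{r_0}}g.$$
By (11), the last term has squared Euclidean norm at most $C\rho^2Q$. It therefore contributes at most $C\rho\sqrt n$ to (13). We claim that
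$$\mathbb E\|M_{U_r-U_{r-1}}g\|_*\le C2^{-r}\rho\sqrt n+C\sqrt D.\tag{14}$$
Summing (14) over $r$ and using (9) proves (13).

Fix $r$. Let $v_j=(U_r-U_{r-1})1_{S_j}$. Let $P_j=M_{1_{S_j}}$; these are mutually orthogonal projections. Consider the increasing $\sigma$-fields
$$\mathcal F_j=\sigma(\nu_{j+r},P_1g,\dots,P_{j-1}g)\quad(1\le j\le J),\qquad\mathcal F_{J+1}=\sigma(g).$$
Both $P_j$ and $v_j$ are $\mathcal F_j$-measurable. Let $\mu_j$ be the conditional law of $P_jg$ given $\mathcal F_j$. Let $\gamma_j$ be the standard Gaussian measure on the range of $P_j$.

*Entropy.* Condition on a value $\nu$ of $\nu_{j+r}$ that has probability $q_\nu>0$. This fixes $P_1,\dots,P_j$. The conditional law of $g$ has relative entropy $\log(1/q_\nu)$ with respect to the standard Gaussian measure. Under the latter measure, these fixed projections are independent. The chain rule for relative entropy therefore gives
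$$\mathbb E\,\mathrm{KL}(\mu_j\|\gamma_j)\le\sum_\nu q_\nu\log(1/q_\nu)\le\mathbb Eh_{j+r}.$$
The last step uses Lemma 4(b) and Jensen's inequality.

*Coupling.* Talagrand's inequality [T2] states that $W_2^2(\mu,\gamma)\le2\,\mathrm{KL}(\mu\|\gamma)$ for a standard Gaussian measure $\gamma$, where $W_2$ is the quadratic Wasserstein distance. Since $\mu_j$ is absolutely continuous, the optimal coupling is given by a map, and it depends measurably on the conditioning [V, Theorem 9.4 and Corollary 5.22].

Let $g_j$ be the image of $P_jg$ under this map. Then $g_j$ is $\mathcal F_{j+1}$-measurable, its conditional law given $\mathcal F_j$ is $\gamma_j$, and
$$\mathbb E\|P_jg-g_j\|_2^2\le2\,\mathbb Eh_{j+r}.$$
Now write
$$M_{U_r-U_{r-1}}g=Z+Z',\qquad Z=\sum_jM_{v_j}g_j,\qquad Z'=\sum_jM_{v_j}(P_jg-g_j).$$

*The error term.* The summands of $Z'$ have disjoint spectra, so they are orthogonal. By (11),
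$$\mathbb E\|Z'\|_2^2\le C\,\mathbb E\sum_jt_{j+r}^2h_{j+r}\le CD.$$

*The main term.* Given $\mathcal F_j$, each coordinate of $M_{v_j}g_j$ is a centered Gaussian with variance $\sigma_j^2=\frac1n\sum_\chi|v_j(\chi)|^2$. Successive conditioning gives
$$\mathbb E\exp\Big(\theta Z_i-\frac{\theta^2}2\sum_j\sigma_j^2\Big)=1\qquad(\theta\in\mathbb R,\ i\in G).$$
By (10) and (11), the bound $\sum_j\sigma_j^2\le144\cdot4^{-r}$ always holds. Hence (4) yields $\mathbb E\|Z\|_\psi\le C2^{-r}$. This proves (14), and so (ii) holds with probability at least $1-e^{-\tau_0}$.

### Step 4: (ii) implies (iii)

Let $A\ge1$ be the bound for $\|a\|_\psi$ in (ii). Take $C_1=4A$ and write $\lambda=\lambda(\rho)$. Pointwise,
$$(z^{>\lambda})^2\le4(a^{>\lambda/2})^2+4b^2,$$
so (2) gives $\|z^{>\lambda}\|_2^2\le C\rho^2n$.

Also $\min(|z|,\lambda)\le|a|+b'$, where $b'=\min(|b|,\lambda)$. For a large enough constant $t\ge C_1$,
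$$\frac1n\sum_i\big(e^{b_i'^2/t^2}-1\big)\le e^{\lambda^2/t^2}\frac{\|b\|_2^2}{nt^2}\le\frac e\rho\cdot\frac{C\rho^2}{t^2}\le1.$$
Thus $\|b'\|_\psi\le t$, which completes (iii). ∎

## 5. Proof of Theorem 1

We first show that, with probability at least $1-Ce^{-c\min\{m,\kappa\}}$,
$$\|Bx\|_1\ge cm\quad\text{for all unit vectors }x\in K(s).\tag{15}$$

Apply Proposition 5 with $R=\sqrt s$ and a small constant $\rho=\rho(L)$. The assumption on $s$ makes $\kappa/(\log(e\kappa)\log(en))$ as large as we wish, so (9) holds. Put $\lambda=\lambda(\rho)$. By (i) and (iii), every unit $x\in K(s)$ satisfies $\|(\xi*x)^{\le\lambda}\|_2^2\ge n/2$. Therefore
$$f_i(x):=\min(|(\xi*x)_i|,\lambda)\quad\text{satisfies}\quad p\sum_if_i(x)\ge\frac m{2\lambda}.$$

Let
$$Y=\sup_{x\in K(s)}\Big|\sum_i(1_\Omega(i)-p)f_i(x)\Big|.$$
Let $y_i=\varepsilon_i1_\Omega(i)$ with independent random signs $\varepsilon_i$. Symmetrization and contraction give $\mathbb E_\Omega Y\le4N(\xi)$, where
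$$N(\xi)=\mathbb E_y\sup_{x\in K(s)}|\langle x,\tilde\xi*y\rangle| .$$

This seminorm satisfies $N(\xi)\le(\mathbb E_y\|\tilde\xi*y\|_2^2)^{1/2}=\sqrt m\,\|\xi\|_2$. By (3) and (4),
$$\mathbb EN(g)\le C\sqrt d\,\mathbb E\|y\|_2\le C\sqrt{dm}.$$
So (1) gives $N(\xi)\le C\sqrt{m(d+\tau)}$ with probability at least $1-e^{-\tau}$.

Fix $\xi$ in both events. Since $0\le f_i\le\lambda$, Talagrand's concentration inequality for empirical processes [M] gives
$$Y\le2\,\mathbb E_\Omega Y+C\lambda(\sqrt{m\tau}+\tau)$$
with probability at least $1-e^{-\tau}$. Take $\tau=cm$ with $c$ small. As $m\ge Cd$, we get $Y\le m/(4\lambda)$. This proves (15).

Now apply (15) with $9s$ in place of $s$. Every $v\in\mathbb R^G$ then satisfies
$$\|v\|_2\le\frac{\|v\|_1}{3\sqrt s}+\frac Cm\|Bv\|_1 .$$
With probability at least $1-e^{-m/3}$ we have $|\Omega|\le2m$, and then $\|Bv\|_1\le2m^{1-1/q}\|Bv\|_q$. For $|S|\le s$, use $\|v\|_1\le\sqrt s\|v_S\|_2+\|v_{S^c}\|_1$ to obtain
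$$\|v_S\|_2\le\frac{\|v_{S^c}\|_1}{2\sqrt s}+\frac C{m^{1/q}}\|Bv\|_q .$$
This is the $\ell_q$-robust null space property. It implies both error bounds [FR, Theorem 4.25]. Since $\min\{m,\kappa\}$ exceeds a large constant, decreasing $c$ puts the probability in the stated form. ∎

## 6. Proof of Theorem 2

By increasing the constant in the theorem, we may assume that $n$ and $\kappa$ are large.

### 6.1. The case $m\le n^{0.95}$

Write $|u|_q=(\frac1n\sum_\chi|u(\chi)|^q)^{1/q}$. Let $\Lambda_q(\Omega)$ be the best constant in
$$|\hat y|_q\le\Lambda_q(\Omega)\|y\|_2\qquad(\operatorname{supp}y\subset\Omega).$$

**Proposition 6.** Let $q>2$, and let $\Omega$ be a fixed set with $\Lambda_q(\Omega)\le\Lambda$. If $|\Omega|\ge C\delta^{-2}s\log(en)$, then $|\Omega|^{-1/2}B$ has $\mathrm{RIP}(s,\delta)$ with probability at least $1-2\exp(-c\delta^2|\Omega|/s)$. Here $c,C$ depend on $L,q,\Lambda$.

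*Proof.* Let $V$ be the set of $s$-sparse unit vectors. Define $A_xy=(x*y)|_\Omega$, so that $Bx=A_x\xi$. For $x\in V$, the Frobenius norm of $A_x$ is $F=\sqrt{|\Omega|}$ and its operator norm is at most $\sqrt s$.

Let $\gamma$ be Talagrand's $\gamma_2$-functional of $\{A_x:x\in V\}$ in the operator norm. Theorem 3.1 of [KMR] gives
$$\mathbb P\Big(\sup_{x\in V}\big|\|A_x\xi\|_2^2-F^2\big|\ge C(\gamma^2+\gamma F+\sqrt sF)+t\Big)\le2\exp\Big(-c\min\Big\{\frac{t^2}{s(\gamma+F)^2},\frac ts\Big\}\Big).$$
Taking $t=\delta F^2/2$, we see that it suffices to prove $\gamma^2\le Cs\log(en)$.

Let $1/r+1/q=1/2$. Hölder's inequality, applied to the adjoint of $A_x$, gives $\|A_x\|\le\Lambda|\hat x|_r$ for all $x$. Let $\mathcal N(u)$ be the covering number of $V$ at scale $u$ in the norm $|\hat x|_r$.

For large scales we use Maurey's method. Each $x\in V$ is the mean of a random element of $\{0,\pm\sqrt s\,e_i\}$. By Hoeffding's inequality at each frequency, the average $x'$ of $k$ independent copies satisfies $\mathbb E|\hat x-\hat x'|_{2r}\le C\sqrt{s/k}$. There are at most $(2n+1)^k$ such averages. Hence, for each $t>0$, the set $V$ splits into at most $\exp(Cst^{-2}\log(en))$ pieces of diameter at most $2t$ in the norm $|\hat x|_{2r}$. (For $t\ge\sqrt s$ one piece suffices.)

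These pieces have diameter at most $2$ in the norm $|\hat x|_2$. By interpolation, they have diameter at most $2t^{1-\theta}$ in the norm $|\hat x|_r$, where $\theta=1/(r-1)\in(0,1)$. Thus
$$\sqrt{\log\mathcal N(u)}\le C\sqrt{s\log(en)}\;u^{-1/(1-\theta)},$$
and the right side is integrable on $[1,\infty)$.

For $u\le1$, the volumetric bound on each support gives $\mathcal N(u)\le n^s(3\sqrt s/u)^s$. Dudley's bound $\gamma\le C\Lambda\int_0^\infty\sqrt{\log\mathcal N(u)}\,du$ finishes the proof. ∎

Let $2/q=0.96$. Bourgain's theorem [B1] (see also [T1]) states that a random set $\Omega'$, with independent selectors of mean $n^{2/q-1}$, satisfies $\mathbb E\Lambda_q(\Omega')\le C_q$. We amplify the probability as follows; polynomial failure bounds are also the subject of [BIK2].

The function $\Lambda_q$ is monotone and subadditive, and it equals $1$ on singletons. The union of $k=\lfloor n^{0.01}\rfloor$ independent copies of $\Omega$ is stochastically contained in $\Omega'$. Hence $\mathbb P(\Lambda_q(\Omega)\le2C_q)^k\ge1/2$, and so
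$$\mathbb P(\Lambda_q(\Omega)>2C_q)\le1/k.$$

Scan $G$ in a fixed order. Close a block as soon as the points selected since the last closure have $\Lambda_q>2C_q$. Each block has $\Lambda_q\le2C_q+1$. Given the scan up to a closure, another block is closed with probability at most $1/k$. Therefore $\Lambda_q(\Omega)\le h(2C_q+1)$ with probability at least $1-k^{-h}$. Choose the integer $h=h(\alpha)$ so that $k^{-h}\le n^{-\alpha-1}$.

Since $s\le m\le n^{0.95}$, we have $s\log(en)\le20d$. Also $\big||\Omega|-m\big|\le\delta m/3$ with probability at least $1-2e^{-c\delta^2m}$. Proposition 6, applied with $\delta/3$, proves Theorem 2 in this case.

### 6.2. A reduction for $m>n^{0.95}$

Let $\rho=c\delta\le1/4$, with $c=c(L)$ small. For a constant $C_*$ as large as we wish, the hypotheses give
$$\rho^2m\ge C_*d,\qquad\rho^2\kappa\ge C_*\log(en),$$
and they give (9) with $R=\sqrt s$. We use a bounded number of events below. Each fails with probability at most $Cn^{1-C_*}$ when $n$ is large, so the total is at most $n^{-\alpha}$.

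Assume the conclusions of Proposition 5 for the parameters $(s,\sqrt s,\rho)$, and put $\lambda=\lambda(\rho)$.

Let $\mathcal M$ be a union of $1/4$-nets of the unit spheres of the $s$-dimensional coordinate subspaces, with $|\mathcal M|\le\binom ns9^s\le e^{4d}$. By (i) and the usual net argument for quadratic forms, it suffices to prove
$$\big|\|z\|_\Omega^2-p\|z\|_2^2\big|\le C\rho m\qquad(z=\xi*x,\ x\in\mathcal M).\tag{16}$$

Inequality (5) with $\tau=4d+\rho^2m$ gives the following fact.

**(★)** Take any family of at most $e^{4d}$ vectors $a$ that depend only on $\xi$ and satisfy $\|a\|_\psi\le C$. With probability at least $1-2e^{-\rho^2m}$, all of them satisfy $\big|\|a\|_\Omega^2-p\|a\|_2^2\big|\le C'\rho m$.

### 6.3. The case $m>n^{0.95}$ and $s\le n^{0.9}$

Let $\rho_1=\sqrt{\rho p}$. Then
$$\rho_1^2n=\rho m\ge\sqrt{dm}\ge dn^{0.02}.$$
So Proposition 5 also applies to $(s,\sqrt s,\rho_1)$, with failure probability at most $2\exp(-n^{0.02})$.

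By (iii), the vectors $z^{\le\lambda(\rho_1)}$ are covered by (★), and $\|z^{>\lambda(\rho_1)}\|_2^2\le C\rho m$. These two parts of $z$ have disjoint supports, so (16) follows.

### 6.4. The case $m>n^{0.95}$ and $s>n^{0.9}$

Here
$$s\ge\kappa^9,\qquad\kappa\ge C_*\log(en),\qquad\kappa^{-1/2}\le\rho.$$
By (iii), the vectors $z^{\le3\lambda}$ are covered by (★), and $p\|z^{>3\lambda}\|_2^2\le C\rho^2m$. It remains to prove
$$\|z^{>3\lambda}\|_\Omega^2\le C\rho m\qquad(x\in\mathcal M).\tag{17}$$
Put $T=\kappa^3$ and $R=\kappa^4$.

**Step 1: entries larger than $T$.** Let $k=\lfloor s/\kappa^4\rfloor$. Apply Proposition 5 to $\tilde\xi$ with parameters $(k,\sqrt k,\kappa^{-1/2})$. Condition (9) holds because $s\ge k\log^4(en)$. The failure probability is at most $2e^{-\kappa}$.

By (ii) and (3), every $k$-sparse unit vector $y$ and every $v\in K(s)$ satisfy
$$|\langle\xi*v,y\rangle|=|\langle v,\tilde\xi*y\rangle|\le C\sqrt d.$$
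Thus the squares of the $k$ largest entries of $|\xi*v|$ sum to at most $Cd$. Since $kT^2>Cd$ for large $\kappa$, fewer than $k$ entries exceed $T$. Hence
$$\|(\xi*v)^{>T}\|_2^2\le Cd\qquad(v\in K(s)).\tag{18}$$

**Step 2: splitting $x$.** Use Maurey's method again, now with a union bound over $\hat G$. Each $x\in\mathcal M$ is within distance $R$, in the norm $\|\hat x\|_\infty$, of an average of $\lceil Cs\log(en)/R^2\rceil$ elements of $\{0,\pm\sqrt s\,e_i\}$. So $\mathcal M$ splits into at most $\exp(Cs/\kappa^6)$ classes of diameter at most $2R$ in this norm.

Choose a representative $x'$ in each class. Then $x=x'+2x''$ with $x''\in K(s,R)$. Put $z'=\xi*x'$ and $z''=\xi*x''$. Since $|z|\le3\max(|z'|,|z''|)$ pointwise,
$$\|z^{>3\lambda}\|_\Omega^2\le9\|(z')^{>\lambda}\|_\Omega^2+9\|(z'')^{>\lambda}\|_\Omega^2.\tag{19}$$

For each representative, apply (6) with
$$f_i=T^{-2}(z'_i)^21_{\{\lambda<|z'_i|\le T\}},\qquad A=e,\qquad\tau=Cs/\kappa^6+\kappa.$$
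Together with (iii) and (18), this shows that with probability at least $1-e^{-\kappa}$ all representatives satisfy
$$\|(z')^{>\lambda}\|_\Omega^2\le C(\rho^2m+s+\kappa^7+d)\le C\rho m.$$

**Step 3: moderate entries of $z''$.** Apply Proposition 5 with parameters $(s,R,\kappa^{-0.4})$. Now $D\le Cs\log^2\kappa$, so (9) holds for large $\kappa$. The failure probability is at most $2\exp(-s\kappa^{-7.8})\le2e^{-\kappa}$. With $\mu=\lambda(\kappa^{-0.4})$, every $v\in K(s,R)$ satisfies
$$\|\min(|\xi*v|,\mu)\|_\psi\le C,\qquad\|(\xi*v)^{>\mu}\|_2^2\le Cn\kappa^{-0.8}.\tag{20}$$

Let $a=z''1_{\{\lambda<|z''|\le8\mu\}}$. By (20), $\|a\|_\psi\le C$. By (iii) for $(s,\sqrt s,\rho)$, also $\|a\|_2^2\le C\rho^2n$. Hence (★) gives $\|a\|_\Omega^2\le C\rho m$ for all $x\in\mathcal M$.

**Step 4: entries of $z''$ between $8\mu$ and $T$.** We apply Lemma 4 to the rows $(\xi_{i-j})_{j\in G}$, $i\in G$, and their negatives.

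Let $\phi_i=\xi_i^2-1$. By the subgaussian tail bound and Bernstein's inequality, with probability at least $1-Cne^{-\kappa}$,
$$\|\xi\|_\infty\le\kappa,\qquad\|\hat\phi\|_\infty\le C\sqrt{n\kappa}.$$
On this event $T\|\xi\|_\infty\le\sqrt s$. Moreover, for a probability vector $\pi$ with $\|\pi\|_2^2\le8/s$,
$$\sum_i\Big(\sum_j\pi_j\xi_{i-j}^2-1\Big)^2=\|\phi*\pi\|_2^2\le Cn\kappa\cdot\frac8s\le C\kappa^2 .$$
So Lemma 4 applies with $k_0=C\kappa^2$. Its labelling depends on $\xi$ but not on $\Omega$.

Let $x^{(j)}$ be the approximants of $x''$, and let $J\le C\log\kappa$ be the last index with $t_J\ge2\mu$. For $j\le J$ define
$$E_j=\{i:\ |(\xi*x^{(j)})_i|>t_j\}.$$
Given $\xi$, this set is determined by $\nu_j$. Since $x^{(j)}/2\in K(s,R)$, estimate (20) gives $t_j^2|E_j|\le Cn\kappa^{-0.8}$.

Apply (6) with $A=\kappa^{0.3}$ and $\tau=h_j+\kappa$, and take a union bound using Lemma 4(b). With probability at least $1-e^{-\kappa}$, for all $j\le J$ and all labels,
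$$|\Omega\cap E_j|\le\frac{C}{\log\kappa}\big(m\kappa^{-1/2}t_j^{-2}+h_j+\kappa\big).$$

If $8\mu<|z''_i|\le T$, then $2t_j<|z''_i|\le4t_j$ for some $1\le j\le J$. By Lemma 4(a), such an index $i$ lies in $E_j$, with at most $k_0$ exceptions for each $j$. Lemma 4(c) gives $\sum_jt_j^2h_j\le Cd\log\kappa$. Therefore
$$\begin{aligned}\sum_{\substack{i\in\Omega\\8\mu<|z''_i|\le T}}(z''_i)^2&\le16\sum_{j\le J}t_j^2\big(|\Omega\cap E_j|+k_0\big)\\&\le\frac C{\log\kappa}\big(Jm\kappa^{-1/2}+d\log\kappa+\kappa^7\big)+C\kappa^8\ \le\ C\rho m .\end{aligned}$$

Together with Step 3 and (18), this gives $\|(z'')^{>\lambda}\|_\Omega^2\le C\rho m$. Now (19) yields (17), and Theorem 2 is proved. ∎

## 7. Proof of Theorem 3

Put $\omega_\chi=|\hat\xi(\chi)|^2/n$, so that $\|\xi*x\|_2^2=\sum_\chi\omega_\chi|\hat x(\chi)|^2$. Fix $0<\varepsilon<1/2$. We find an event $E$ with $\mathbb P(E)\to1$ and an $s$-sparse unit vector $x$, both depending only on $\xi$, such that
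$$\mathbb E\big[1_E\|\xi*x\|_2^2\big]\le2\varepsilon n.$$
Since $\mathbb E_\Omega\|Bx\|_2^2=p\|\xi*x\|_2^2$ and $\varepsilon$ is arbitrary, Markov's inequality then proves the theorem.

**The group $\mathbb Z_n$.** The variables $\omega_l$ with $0<l<n/2$ are independent standard exponentials. Let $h=\lceil\kappa/\varepsilon\rceil=o(\log n)$. Take at least $n/(8h)$ disjoint blocks of $2h+1$ consecutive frequencies in this range.

Call a block good if $\omega_l\le\varepsilon$ throughout it. A block is good with probability between $(\varepsilon/2)^{2h+1}=n^{-o(1)}$ and $1/2$. So the event $E$ that some block is good has probability tending to $1$.

Let $l_0$ be the centre of the first good block. Put $x_j=s^{-1/2}e^{2\pi \mathrm ijl_0/n}$ for $0\le j<s$, and $x_j=0$ otherwise. Then
$$|\hat x(l)|^2\le\frac{n^2}{4s\operatorname{dist}(l,l_0)^2},$$
where the distance is cyclic. So the sum of $|\hat x(l)|^2$ outside the block is at most $\varepsilon n/2$.

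Given $l_0$, every $\omega_l$ has conditional mean at most $2$, because each earlier block is conditioned on an event of probability at least $1/2$. Hence $\mathbb E[\|\xi*x\|_2^2\mid l_0]\le2\varepsilon n$. Since $\xi$ is real, the normalized real or imaginary part of $x$ does at least as well as $x$.

**The group $\mathbb Z_2^k$.** Here the $\omega_\chi$ are independent and identically distributed. Put $\beta=\mathbb P(\omega_\chi\le\varepsilon)>0$. Let $h=2^r$ be the least power of two with $h\ge\max\{\kappa,\log n\}$. Then $h/(r+1)=o(\log n)$.

Let $Y$ count the $r$-dimensional affine subspaces of $\hat G$ on which $\omega_\chi\le\varepsilon$. An $r$-dimensional affine subspace contains at most $h^{j+1}$ affine subspaces of dimension $j$. Each of these lies in a uniformly random $r$-dimensional one with probability at most $(h/n)^{j+1}$. Since $2^j/(j+1)$ is nondecreasing,
$$\frac{\operatorname{Var}Y}{(\mathbb EY)^2}\le\sum_{j=0}^r\Big(\frac{h^2}n\Big)^{j+1}\beta^{-2^j}\le\sum_{j=0}^r\Big(\frac{h^2\beta^{-h/(r+1)}}n\Big)^{j+1}\longrightarrow0 .$$
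So the event $E=\{Y>0\}$ has probability tending to $1$.

On $E$, let $x$ be a unit vector whose Fourier transform is a positive multiple of the indicator of such a subspace. It has $n/h\le s$ nonzero entries, and $\|\xi*x\|_2^2\le\varepsilon n$. ∎
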